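\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{theorem}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dra}{\dashrightarrow}
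\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Density of orbits on non-uniruled varieties]{Density of orbits of rational self-maps of non-uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a dominant rational self-map of a non-uniruled variety $X$ over an algebraically closed field $K$ of characteristic $0$. We show that if the transcendence degree of $K$ over $\Q$ exceeds $2\dim(X)$, then $\varphi$ has either a non-constant invariant rational function or a Zariski dense orbit in $X(K)$. Nothing is assumed about the field of definition of $X$ and $\varphi$. Thus, for non-uniruled varieties of any given dimension, the Zariski dense orbit conjecture holds over all but finitely many algebraically closed fields; the field $\Qbar$ is among those left open. The result extends to all finitely generated monoids of dominant rational self-maps, commutative or not.
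\end{abstract}

\maketitle

\section{Introduction}
\label{intro section}

The subject of this paper is the Zariski dense orbit conjecture. It is due to Medvedev and Scanlon \cite[Conjecture~7.14]{MS} and to Amerik, Bogomolov and Rovinsky \cite{ABR}, and it strengthens a conjecture of Zhang \cite{Zhang}.

\begin{conjecture}
\label{ZDO}
Let $\varphi$ be a dominant rational self-map of an irreducible variety $X$ over an algebraically closed field $K$ of characteristic $0$. If every $\varphi$-invariant rational function on $X$ is constant, then some point of $X(K)$ has a well-defined and Zariski dense forward orbit.
\end{conjecture}

For uncountable $K$, Conjecture~\ref{ZDO} is a theorem of Amerik and Campana \cite{AC} (see also \cite{BGR}). For arbitrary $K$, the known cases include coordinatewise polynomial maps \cite{MS}, abelian varieties (Ghioca and Scanlon \cite{GS}), semiabelian varieties \cite{GSat}, and endomorphisms of projective surfaces \cite{Xie-surfaces, JXZ}. Over $\Qbar$, birational maps of threefolds with first dynamical degree larger than $1$ are treated in \cite{MX}. These proofs rely on a group law, a product structure, or the smallness of the dimension. We consider all non-uniruled varieties. Besides abelian varieties, this class contains the Calabi--Yau and hyperk\"ahler varieties of every dimension.

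\begin{theorem}
\label{cyclic theorem}
Let $K$ be an algebraically closed field of characteristic $0$, let $X$ be an irreducible non-uniruled variety of dimension $d$ over $K$, and let $\varphi:X\dra X$ be a dominant rational map. If $\trdeg_\Q K>2d$, then the following are equivalent:
\begin{enumerate}
\item[(1)] some point of $X(K)$ has a well-defined, Zariski dense $\varphi$-orbit;
\item[(2)] every $h\in K(X)$ satisfying $h\circ\varphi=h$ is constant.
\end{enumerate}
\end{theorem}

The transcendence degree in Theorem~\ref{cyclic theorem} is measured over $\Q$, and this is what separates it from earlier results over large fields. It is known that a dense orbit exists if $K$ has transcendence degree at least $d$ \emph{over a field of definition of $X$ and $\varphi$} (see \cite[Section~1.2]{Xie-remarks}), since the generic point of $X$ over that field is then a $K$-point. This does not prove Conjecture~\ref{ZDO} over any field of finite transcendence degree, because the equations of $X$ and $\varphi$ may use up all the transcendental elements of $K$. Non-uniruled varieties with interesting dynamics can require a great many parameters: for the hypersurfaces of multidegree $(2,\dots,2)$ in $(\bP^1)^{d+1}$, the number of moduli grows exponentially with $d$. The hypothesis of Theorem~\ref{cyclic theorem} involves only $K$ and $d$, and for each $d$ it excludes only $2d+1$ fields up to isomorphism.

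Ghioca and Scanlon proved their theorem for finitely generated commutative monoids, and they asked which restrictions on the monoid are needed in general \cite[Section~1]{GS}. Our method does not use commutativity. It also produces orbits of the largest possible dimension when invariant functions do exist. We write $\OO_S(x)$ for the orbit of a point $x$ under a monoid $S$, and $K(X)^S$ for the field of $S$-invariant rational functions.

\begin{theorem}
\label{general theorem}
Let $K$ and $X$ be as in Theorem~\ref{cyclic theorem}, with $\trdeg_\Q K>2d$. Let $S$ be a finitely generated monoid of dominant rational self-maps of $X$, and let $U\subseteq X$ be a nonempty Zariski open subset. Then there exists $x\in U(K)$ such that each element of $S$ is defined at $x$, the orbit $\OO_S(x)$ lies in $U$, and
$$\dim\overline{\OO_S(x)}=d-\trdeg_K K(X)^S.$$
In particular, $\OO_S(x)$ is Zariski dense if $K(X)^S=K$.
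\end{theorem}

For example, suppose that $X$ is defined over a finitely generated field of transcendence degree larger than $2d$, and that over the algebraic closure it carries such a monoid with no non-constant invariant function. Then the rational points of $X$ become Zariski dense over a finite extension. The theorem also extends to arbitrary varieties with an invariant volume form of finite mass, for instance to automorphism groups of Coble's rational surfaces.

\begin{cor}
\label{finite volume}
In Theorem~\ref{general theorem}, the assumption that $X$ is non-uniruled can be replaced by the following one: there is a nonzero rational $m$-canonical form $\omega$ on $X$, preserved by each element of $S$ up to a constant factor, whose order along every divisor over $X$ is larger than $-m$.
\end{cor}

Our results fall short of Conjecture~\ref{ZDO} in two respects.
\begin{enumerate}
\item[(i)] We do not treat fields of transcendence degree at most $2d$, and in particular we do not treat $\Qbar$. So, over these fields, we do not recover the theorem of \cite{GS}.
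\item[(ii)] Apart from Corollary~\ref{finite volume}, we do not treat uniruled varieties. The central step of our proof is false for them (see Example~\ref{parabolic example}).
\end{enumerate}
We also point out that the proof uses the existence of good minimal models in characteristic $0$, established in the recent preprints \cite{OAI-mmp, OAI-abundance}. If $X$ is assumed to have nonnegative Kodaira dimension, then this input is needed only in dimension at most $d-1$, so that for $d\le 4$ the classical results (see \cite{KMM}) suffice.

We now outline the argument. We view $X$ as the geometric generic fiber of a family over a $\Qbar$-variety $B$ of dimension $\trdeg_\Q K$. Suppose that $B$ has a subvariety of dimension at most $d$ over which no new invariant functions appear. There is then enough room to make a $K$-point of $X$ specialize to the generic point of the corresponding fiber, and such a point has the required orbit. The difficulty is that new invariant functions appear over countably many subvarieties of $B$, with no bound on their degrees, and a priori these could include every proper subvariety of $B$. However, the number of independent invariants can drop at most $d$ times. Hence there is a fiber at which it does not drop along any algebraic curve, and the invariants of this fiber extend to formal power series along every arc, algebraic or not.

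The main point is that the existence of these formal invariants forces the existence of equally many rational ones (Theorem~\ref{formal theorem}). We prove this by counting sections, in the tradition of Siegel's algebraicity argument (see \cite{Bost} for a modern version). The count could be spoiled by poles of growing order in the coefficients of the power series. The dynamics confines such poles to finitely many divisors on a general orbit closure. A theorem of Nakayama and Zhang \cite{NZ}, together with abundance, then shows that these divisors can be contracted. For results on the deformation of fibrations of Calabi--Yau manifolds in the absence of dynamics, see \cite{Bakker}.

Section~\ref{monoids section} contains the linear algebra used to count invariants, and Section~\ref{non-uniruled section} contains the birational geometry. In Section~\ref{reductions} we reduce Theorem~\ref{general theorem} to a statement about specialization. We study the poles of formal invariants in Section~\ref{auxiliary section}, and we prove the algebraization theorem in Section~\ref{formal section}. The results stated above are deduced in Section~\ref{general section}.

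\section{General results regarding monoids acting on fields}
\label{monoids section}

All fields have characteristic $0$. From now on $S$ is the free monoid on finitely many letters $\sigma_1,\dots,\sigma_s$. An action of $S$ on a ring $R$ is thus a choice of $s$ endomorphisms, and $R^S$ denotes the ring of invariants. Dominant rational self-maps $\varphi_1,\dots,\varphi_s$ of a variety give an action on its function field by $\sigma_i(h)=h\circ\varphi_i$. Passing to the free monoid changes neither orbits nor invariants, and it lets the same monoid act on all members of a family.

We count invariants through ranks of matrices, as in \cite[Section~2]{BGR}. The first lemma is a version of the classical Casoratian criterion.

\begin{lemma}
\label{rank lemma}
Let $S$ act on a field $L$, and let $h_1,\dots,h_n\in L$. Then the rank of the matrix $(\sigma(h_j))_{\sigma\in S,\,1\le j\le n}$ equals the dimension of the $L^S$-vector space spanned by $h_1,\dots,h_n$.
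\end{lemma}

\begin{proof}
Let $N\subseteq L^n$ be the space of all $(a_j)$ such that $\sum_j a_j\sigma(h_j)=0$ for each $\sigma\in S$, and fix $\tau\in S$. The rows indexed by the elements $\tau\sigma$ are obtained by applying the embedding $\tau$ to the whole matrix. They therefore have the same rank as the whole matrix, and so they also cut out $N$. It follows that $\tau(N)\subseteq N$. Now $\tau$ sends the basis of $N$ in reduced echelon form to another such basis, and hence fixes it. Thus $N$ has a basis in $(L^S)^n$. The lemma follows, since $N\cap (L^S)^n$ is the space of $L^S$-linear relations among the $h_j$.
\end{proof}

For a finite tuple $z$ of elements of a ring on which $S$ acts, we let $\bM_n(z)$ be the matrix $(\sigma(\mu(z)))$, whose rows are indexed by $\sigma\in S$ and whose columns are indexed by the monomials $\mu$ of degree at most $n$. If $S$ acts by dominant rational maps on a geometrically integral variety $Y$ over a field $k$, we put
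$$\rho(Y):=\trdeg_k k(Y)^S.$$

\begin{cor}
\label{growth}
If the tuple $z$ generates the field $k(Y)$ over $k$, then $\rank\bM_n(z)$ has order of growth exactly $n^{\dim(Y)-\rho(Y)}$. In particular, $\rho(Y)$ does not change when $k$ is extended.
\end{cor}

\begin{proof}
By Lemma~\ref{rank lemma}, the rank is the Hilbert function of the domain $k(Y)^S[z]$, filtered by degree. This domain has dimension $\dim(Y)-\rho(Y)$. The rank of a matrix is unaffected by a field extension.
\end{proof}

Next, let $R$ be a discrete valuation ring with uniformizer $t$, residue field $L$ and completion $\widehat R$. Suppose that $S$ acts on $R$ and fixes $t$. Then $S$ acts also on each $R/t^n$, on $\widehat R$, and on the field $\widehat R[1/t]$. Both $R^S$ and $\Lambda:=\widehat R^S$ are discrete valuation rings with uniformizer $t$. The ring $\Lambda$ is complete, and $\Lambda[1/t]$ is the fixed field of $\widehat R[1/t]$.

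\begin{definition}
\label{lift definition}
We say that \emph{invariants lift} for $R$ if the reduction map $\Lambda\lra L^S$ is surjective.
\end{definition}

\begin{lemma}
\label{lifting lemma}
With the above notation, the following hold.
\begin{enumerate}
\item[(a)] If $L^S$ is algebraic over the residue field of $R^S$, then invariants lift.
\item[(b)] Invariants lift if and only if $(R/t^{n+1})^S\lra (R/t^n)^S$ is surjective for each $n\ge1$.
\item[(c)] Suppose that invariants lift, and let $V\subseteq\widehat R[1/t]$ be a $\Lambda[1/t]$-subspace of finite dimension. Then the image of $V\cap\widehat R$ in $L$ is an $L^S$-vector space of the same dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each $u\in L^S$ is a simple root of the reduction of a monic polynomial with coefficients in $R^S$. By Hensel's lemma this polynomial has a unique root in $\widehat R$ reducing to $u$, and by uniqueness that root is invariant.

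(b) If all the maps are surjective, we lift an element of $L^S$ step by step. Conversely, suppose that invariants lift. We show by induction on $n$ that $\Lambda$ surjects onto $(R/t^n)^S$, which is enough. Given $y\in(R/t^n)^S$, choose $\lambda\in\Lambda$ with the same residue. Then $y-\lambda=ty'$ for a unique $y'\in R/t^{n-1}$. This element is invariant, so the inductive hypothesis applies to it.

(c) Since $\Lambda[1/t]$ is complete, all norms on $V$ are equivalent. Hence $V\cap\widehat R$ is a free $\Lambda$-module of rank $\dim(V)$. The kernel of its map to $L$ is $t(V\cap\widehat R)$, and $\Lambda/t=L^S$.
\end{proof}

\section{Non-uniruled varieties}
\label{non-uniruled section}

We follow \cite{KM} for the terminology of the minimal model program. A \emph{birational contraction} is a birational map whose inverse contracts no divisor. Our first fact combines the existence of minimal models \cite{OAI-mmp} with log abundance \cite{OAI-abundance}.

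\begin{fact}[Good minimal models]
\label{good models}
Let $Y$ be a smooth projective variety over an algebraically closed field of characteristic $0$. Let $\Delta$ be an effective $\Q$-divisor such that $(Y,\Delta)$ is klt and $K_Y+\Delta$ is pseudo-effective. Then there is a birational contraction $\psi:Y\dra Y'$ to a normal $\Q$-factorial projective variety such that $K_{Y'}+\psi_*\Delta$ is semiample and has the same Iitaka dimension as $K_Y+\Delta$.
\end{fact}

The canonical class of a smooth projective non-uniruled variety is pseudo-effective \cite{BDPP}. The case $\Delta=0$ therefore gives the nontrivial implication in the next statement.

\begin{fact}
\label{nonvanishing}
A smooth projective variety over an algebraically closed field of characteristic $0$ is non-uniruled if and only if it has a nonzero regular pluricanonical form.
\end{fact}

We also need \cite[Proposition~2.3]{NZ}.

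\begin{fact}[Nakayama--Zhang]
\label{NZ fact}
Let $Y$ be a smooth complex projective variety with a nonzero regular pluricanonical form, and let $\pi:Y\lra\bP^1$ be a surjective morphism with connected fibers. If $\pi\circ f=g\circ\pi$ for a dominant rational self-map $f$ of $Y$ and an automorphism $g$ of $\bP^1$, then $g$ has finite order.
\end{fact}

\begin{lemma}
\label{scalar power}
Let $Y$ be as in Fact~\ref{NZ fact}, let $f:Y\dra Y$ be dominant, and let $V$ be a finite-dimensional complex vector space of rational $m$-canonical forms on $Y$ such that $f^*V\subseteq V$. Then some positive power of $f^*$ acts on $V$ as a scalar.
\end{lemma}

\begin{proof}
Suppose not. The invertible operator $f^*$ then has either a nontrivial Jordan block, or two eigenvalues whose quotient is not a root of unity. In either case it preserves a plane on which none of its positive powers is scalar. The quotient of two forms spanning this plane is a non-constant rational function $h$ with $h\circ f=g\circ h$, where $g\in\PGL_2(\C)$ has infinite order.

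Let $C$ be the smooth projective curve whose function field is the algebraic closure of $\C(h)$ in $\C(Y)$. Then $f^*$ maps $\C(C)$ into itself. It does so surjectively, as one sees by comparing degrees over $\C(h)=f^*\C(h)$. We obtain an automorphism of $C$ of infinite order which preserves the isomorphism class of the ample line bundle $h^*\OO(1)$. This forces $C\cong\bP^1$. After resolving the indeterminacy of $Y\dra C$, we contradict Fact~\ref{NZ fact}.
\end{proof}

For the rest of this section, $M$ is a countable field and $F$ is a smooth projective integral $M$-scheme of dimension $e\ge1$, with function field $L$. We do not require $F$ to be geometrically connected. We assume that $F$ has a nonzero regular pluricanonical form, and that $S$ acts on $L$ with $L^S=M$.

Let $\cV$ be the set of normalized divisorial valuations of $L$ over $M$. We regard the prime divisors of $F$ as elements of $\cV$. For each $\sigma\in S$ the extension $L/\sigma(L)$ is finite. Hence for $v\in\cV$ we can write $v\circ\sigma=\ell\cdot\sigma_*v$, with $\sigma_*v\in\cV$ and $\ell$ a positive integer. If $\omega$ is a rational $m$-canonical form on $F$, we denote by $v(\omega)$ its order along $v$, computed on any smooth model on which $v$ is a divisor. The ramification formula reads
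\[
v(\sigma\omega)+m=\ell\cdot\bigl((\sigma_*v)(\omega)+m\bigr).\tag{$*$}
\]

Part (a) of the next result is a form of Cantat's finiteness theorem for totally invariant hypersurfaces \cite{Cantat}. Part (b) is special to non-uniruled varieties.

\begin{prop}
\label{contraction}
Let $\cT\subseteq\cV$ satisfy $\sigma_{i*}\cT\subseteq\cT$ for each $i$. Suppose that only finitely many prime divisors of $F$ lie outside $\cT$, and let $E$ be their sum. Then:
\begin{enumerate}
\item[(a)] the number of components of $E$ is bounded in terms of $F$ alone;
\item[(b)] for each divisor $H$ on $F$ we have
$$\dim_M\bigcup_{j\ge0}H^0(F,nH+jE)=O(n^e)\quad\text{as }n\to\infty.$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $M'$ be the algebraic closure of $M$ in $L$. It is a finite extension of $M$, on which $S$ acts by automorphisms, and $F$ is geometrically integral over $M'$. A bar will denote base change from $M'$ to its algebraic closure.

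For $m\ge1$, let $V_m$ be the set of rational $m$-canonical forms $\omega$ such that
$$v(\omega)\ge -m\text{ for all }v\in\cV,\qquad v(\omega)\ge0\text{ for all }v\in\cT.$$
This is an $M'$-subspace of $H^0(F,m(K_F+E))$, so it has finite dimension. By $(*)$ and the hypothesis on $\cT$, it is stable under $S$.

\begin{claim}
\label{one dimensional}
We have $\dim_{M'}V_m\le1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{one dimensional}.]
We may assume $V_m\ne0$. Let $G$ be the group of bijections of $V_m$ which are semilinear with respect to some automorphism of $M'/M$, taken modulo multiplication by nonzero elements of $M'$. It contains $\PGL_{M'}(V_m)$ with finite index, and $S$ maps to $G$.

Each $\sigma\in S$ has a positive power which acts trivially on $M'$. Embedding $M'$ in $\C$ and applying Lemma~\ref{scalar power} to this power, we see that $\sigma$ has finite order in $G$. The image of $S$ is therefore a finitely generated torsion group. It has a linear subgroup of finite index, and so it is finite by Schur's theorem on torsion linear groups.

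Let $h\in L$ be the quotient of two nonzero elements of $V_m$. Then $\sigma(h)$ depends only on the image of $\sigma$ in $G$. Thus the orbit of $h$ is a finite set permuted by $S$, and its elementary symmetric functions lie in $L^S=M$. Hence $h\in M'$.
\end{proof}

Choose a rational number $0<\epsilon\le 1/2$ such that $(\overline F,2\epsilon\overline E)$ is log canonical. Then $(F,2\epsilon E)$ is log canonical and $(\overline F,\epsilon\overline E)$ is klt. If $v\in\cV$ is exceptional over $F$, then its discrepancy $a_v$ with respect to the smooth variety $F$ is at least $1$, and so
$$\epsilon\, v(E)\le (a_v+1)/2\le a_v.$$
Suppose that $m\epsilon$ is an integer, and let $\omega\in H^0(F,m(K_F+\epsilon E))$. For exceptional $v$ we get $v(\omega)\ge ma_v-m\epsilon\, v(E)\ge0$. The order of $\omega$ is at least $-m$ along the components of $E$, which are not in $\cT$, and it is nonnegative along all other prime divisors of $F$. Hence $\omega\in V_m$. Since some multiple of $K_F$ is effective, Claim~\ref{one dimensional} shows that $K_{\overline F}+\epsilon\overline E$ has Iitaka dimension $0$.

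Fact~\ref{good models} now provides a birational contraction $\psi:\overline F\dra F'$ with
$$K_{F'}+\epsilon\,\psi_*\overline E\sim_\Q0.$$
The divisor $K_{F'}=\psi_*K_{\overline F}$ is $\Q$-linearly equivalent to an effective divisor. Since $F'$ is projective, we conclude that $\psi_*\overline E=0$.

The number of prime divisors contracted by $\psi$ is at most the Picard number of $\overline F$, which proves (a). Every prime divisor of $F'$ is the transform of a prime divisor of $\overline F$ not contained in $\overline E$. Therefore
$$H^0(\overline F,n\overline H+j\overline E)\subseteq H^0(F',n\psi_*\overline H)\quad\text{for all }j\ge0.$$
The right-hand side has dimension $O(n^e)$, and $[M':M]$ is finite. This proves (b).
\end{proof}

\section{Reductions}
\label{reductions}

Let $K$, $X$ and $U$ be as in Theorem~\ref{general theorem}, and let $\varphi_1,\dots,\varphi_s$ generate the given monoid. These data descend to an algebraically closed subfield of $K$ whose transcendence degree is finite and larger than $2d$. In view of Corollary~\ref{growth}, we may assume that $r:=\trdeg_\Q K$ is finite.

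We are free to shrink $U$. So we may assume that $U$ is affine, that each $\varphi_i$ is defined on $U$, and that $U$ is also an open subset of a smooth projective model of $X$, to which each $\varphi_i$ maps $U$ by an \'etale morphism. Spreading out, we obtain:
\begin{itemize}
\item a smooth irreducible affine variety $B$ over $\Qbar$ with an \'etale morphism $B\lra\bA^r$, such that $K$ is an algebraic closure of $\Qbar(B)$;
\item a smooth projective morphism $\cX\lra B$ with geometrically connected fibers, and an affine open subset $\cU\subseteq\cX$ which meets every fiber and satisfies $\cU\times_B\Spec K=U$;
\item \'etale $B$-morphisms $\varphi_i:\cU\lra\cX$ extending the given maps;
\item a finite tuple $z$ which generates the coordinate ring of $\cU$ over that of $B$.
\end{itemize}

For a scheme-theoretic point $b\in B$, we let $\kappa(b)$ be its residue field and $X_b$ the fiber above it, and we set
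$$\delta(b):=\trdeg_\Q\kappa(b),\qquad \rho(b):=\rho(X_b).$$
If $\eta$ is the generic point of $B$, then $\rho(\eta)=\trdeg_K K(X)^S$ by Corollary~\ref{growth}. By Fact~\ref{nonvanishing} and upper semicontinuity, each $X_b$ has a nonzero regular pluricanonical form. The generic point $\xi_b$ of $X_b$ lies in $\cU$ and is fixed by each $\varphi_i$. Hence $S$ acts on the local ring $\OO_{\cX,\xi_b}$, and $\bM_n(z)$ has entries in this ring.

\begin{lemma}
\label{semicontinuity}
If $b$ lies in the closure of $b'$, then $\rho(b')\le\rho(b)$.
\end{lemma}

\begin{proof}
The point $\xi_b$ lies in the closure of $\xi_{b'}$. So a minor of $\bM_n(z)$ which is nonzero at $\xi_b$ is also nonzero at $\xi_{b'}$, and we apply Corollary~\ref{growth}.
\end{proof}

\begin{lemma}
\label{a good fiber suffices}
In order to prove Theorem~\ref{general theorem}, it is enough to find a point $b\in B$ such that $\delta(b)\le d$ and $\rho(b)=\rho(\eta)$.
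\end{lemma}

\begin{proof}
The regular local ring $\OO_{B,b}$ has dimension $c:=r-\delta(b)\ge d+1$. Let $t_0,\dots,t_{c-1}$ be a regular system of parameters. Since $\cX$ is smooth over $B$, it is also a regular system of parameters of $A:=\OO_{\cX,\xi_b}$. Choose $y_1,\dots,y_d\in A$ whose residues $\bar y_j$ are algebraically independent over $\kappa(b)$, and put
$$\mathfrak p:=(t_1-y_1t_0,\ \dots,\ t_d-y_dt_0)\subseteq A.$$
Then $A/\mathfrak p$ is a regular local ring with parameters $t_0,t_{d+1},\dots,t_{c-1}$, and $\mathfrak p$ is a prime ideal of height $d$.

On associated graded rings, the homomorphism $\OO_{B,b}\lra A/\mathfrak p$ induces the map
$$\kappa(b)[T_0,\dots,T_{c-1}]\lra\kappa(\xi_b)[T_0,T_{d+1},\dots,T_{c-1}]$$
which sends $T_j$ to $\bar y_jT_0$ for $1\le j\le d$ and fixes the other variables. This map is injective because the $\bar y_j$ are algebraically independent. Hence $\OO_{B,b}\lra A/\mathfrak p$ is injective, which means that $\mathfrak p$ is a point of $X_\eta$. It has codimension $d$ in $X_\eta$, so it is closed. Embedding its residue field in $K$ over $\kappa(\eta)$, we get a homomorphism $A\lra K$, and with it a point $x\in U(K)$.

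Since $S$ acts on $A$, and $\Spec A$ maps to $\cU$, the orbit of $x$ is well-defined and lies in $U$. The rank of the value of $\bM_n(z)$ at $x$ is the Hilbert function of $\overline{\OO_S(x)}\cap U$ in the affine embedding given by $z$. A minor which is nonzero at $\xi_b$ is a unit of $A$, so it is nonzero at $x$. A minor which is nonzero at $x$ is nonzero at $\xi_\eta$. Corollary~\ref{growth} therefore gives
$$d-\rho(b)\le\dim\overline{\OO_S(x)}\le d-\rho(\eta),$$
and the two bounds agree.
\end{proof}

\section{Auxiliary results}
\label{auxiliary section}

In this section and the next one we work over a formal disc. Let $k$ be a countable algebraically closed field. By a \emph{family over $k[[t]]$} we mean a smooth projective $k[[t]]$-scheme $\cX$ with geometrically connected fibers of dimension $d$, together with an open subset $\cU$ meeting the closed fiber $X_0$, and \'etale $k[[t]]$-morphisms $\varphi_1,\dots,\varphi_s:\cU\lra\cX$.

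Let $R$ be the local ring of $\cX$ at the generic point of $X_0$. It is a discrete valuation ring with uniformizer $t$ and residue field $L:=k(X_0)$, and $S$ acts on it fixing $t$. We say that invariants lift for $\cX$ if they lift for $R$. We write
$$M:=L^S,\qquad \Lambda:=\widehat R^S,\qquad e:=d-\rho(X_0).$$
For a finite tuple $z$ of elements of $R$, let $V_n(z)$ be the $\Lambda[1/t]$-span of the monomials in $z$ of degree at most $n$, and let $W_n(z)$ be the image of $V_n(z)\cap\widehat R$ in $L$. Thus $W_n(z)$ is made up of the leading coefficients of polynomials in $z$ whose coefficients are formal invariants. Our aim is to control the poles of these functions.

\emph{For the rest of this section we assume that $X_0$ has a nonzero regular pluricanonical form, that invariants lift, and that $e\ge1$.}

The field $M$ is finitely generated over $k$. Choose a projective variety $Y$ with function field $M$, and a birational morphism $X'\lra X_0$ from a smooth projective variety such that $X'\dra Y$ is a morphism. Let $F$ be its generic fiber. Since $K_F=K_{X'}|_F$, the $M$-scheme $F$ satisfies the assumptions made before Proposition~\ref{contraction}, and we use the notation $\cV$ introduced there.

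\begin{definition}
\label{tame definition}
A valuation $v\in\cV$ is \emph{tame} if for each finite tuple $z$ in $R$ there is an integer $c\ge0$ such that $v(w)\ge-cn$ for all $n\ge1$ and all $w\in W_n(z)$.
\end{definition}

\begin{lemma}
\label{tame stable}
If $v$ is tame, then $\sigma_*v$ is tame for each $\sigma\in S$.
\end{lemma}

\begin{proof}
The map $\sigma$ is $\Lambda[1/t]$-linear and preserves $\widehat R$. Hence $\sigma(W_n(z))\subseteq W_n(\sigma z)$, and we apply the definition to $v$ and the tuple $\sigma z$.
\end{proof}

Let $\cD$ be the set of prime divisors $D$ of $X_0$ such that $D$ meets $\cU$ and $\ord_D$ is trivial on $M$. By taking strict transforms we identify $\cD$ with a set of prime divisors of $F$. It contains all but finitely many of them.

For $D\in\cD$, let $A_D$ be the local ring of $\cX$ at the generic point of $D$. This is a regular local ring of dimension $2$, and $R$ is its localization at the prime ideal $tA_D$. In particular $A_D/t^n\subseteq R/t^n$ for each $n$. The $t$-adic completion $\widehat A_D$ is therefore a subring of $\widehat R$, and
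$$\widehat A_D[1/t]\cap\widehat R=\widehat A_D.$$
We say that $D$ is \emph{$n$-regular} if the image of $\Lambda$ in $R/t^n$ lies in $A_D/t^n$. We say that $D$ is \emph{regular} if it is $n$-regular for all $n$, that is, if $\Lambda\subseteq\widehat A_D$.

\begin{lemma}
\label{regular is tame}
A regular divisor $D\in\cD$ is tame. If the entries of $z$ lie in $A_D$, then one can take $c=0$ in Definition~\ref{tame definition}.
\end{lemma}

\begin{proof}
Choose $a\in A_D\setminus tA_D$ such that the entries of $az$ lie in $A_D$, taking $a=1$ if possible. For $y\in V_n(z)\cap\widehat R$ we have $a^ny\in\widehat A_D[1/t]\cap\widehat R=\widehat A_D$. Reducing modulo $t$ gives $\ord_D(\bar y)\ge-n\ord_D(\bar a)$.
\end{proof}

\begin{lemma}
\label{finite at each order}
For each $n\ge1$, all but finitely many $D\in\cD$ are $n$-regular.
\end{lemma}

\begin{proof}
Choose $\lambda_1,\dots,\lambda_q\in\Lambda$ whose residues generate the field $M$ over $k$. Modulo $t^n$ they agree with elements of $R$, and an element of $R$ lies in $A_D$ for all but finitely many $D$. So it suffices to show that $D$ is $n$-regular whenever the images of the $\lambda_j$ lie in $A_D/t^n$.

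Let $\Lambda'\subseteq\Lambda$ be the preimage of $A_D/t^n$. This subring contains $k[[t]]$, the $\lambda_j$, and $t^n\Lambda$. If $\lambda\in\Lambda'$ has nonzero residue, then this residue is a unit of $A_D/t$, because $\ord_D$ is trivial on $M$. Hence $\lambda^{-1}\in\Lambda'$. It follows that $\Lambda'$ surjects onto $M$, that is, $\Lambda=\Lambda'+t\Lambda$. Iterating, we get $\Lambda=\Lambda'+t^n\Lambda=\Lambda'$.
\end{proof}

\begin{lemma}
\label{transport}
Let $D,D'\in\cD$ satisfy $D'=\sigma_{i*}D$ for some $i$. Then $D$ is $n$-regular if and only if $D'$ is $n$-regular.
\end{lemma}

\begin{proof}
The \'etale morphism $\varphi_i$ maps the generic point of $D$ to that of $D'$. Hence $\sigma_i:A_{D'}/t^n\lra A_D/t^n$ is a flat local homomorphism, and so it is faithfully flat. Any $y\in R/t^n$ can be written as $a/a'$, where $a,a'\in A_{D'}/t^n$ and $a'$ is nonzero modulo $t$. By faithful flatness, $a'$ divides $a$ if and only if $\sigma_i(a')$ divides $\sigma_i(a)$. Thus $y\in A_{D'}/t^n$ if and only if $\sigma_i(y)\in A_D/t^n$. It remains to note that $\sigma_i(y)=y$ when $y$ comes from $\Lambda$.
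\end{proof}

The exceptional set in Lemma~\ref{finite at each order} may grow with $n$. We now show that it eventually stops growing.

\begin{lemma}
\label{almost all regular}
All but finitely many $D\in\cD$ are regular.
\end{lemma}

\begin{proof}
We make $\cD$ into an undirected graph by joining $D$ to $D'$ whenever $D'=\sigma_{i*}D$ for some $i$. By Lemmas~\ref{finite at each order} and \ref{transport}, the divisors which are not $n$-regular form a finite set which is a union of connected components. So each divisor which is not regular lies in a finite connected component. It suffices to prove that the graph has only finitely many finite components.

Call $D'\in\cD$ \emph{interior} if, for each $i$, every $v\in\cV$ with $\sigma_{i*}v=D'$ belongs to $\cD$. The rational self-map of $F$ defined by $\sigma_i$ restricts to a finite morphism between two dense open subsets. Hence, for all but finitely many $D'$, each such $v$ is a prime divisor of $F$. Only finitely many prime divisors of $F$ lie outside $\cD$. Therefore all but finitely many vertices are interior, and only finitely many components contain a vertex which is not interior.

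Now let $\cE$ be a finite union of finite components consisting entirely of interior vertices. If $\sigma_{i*}v\in\cE$, then $v\in\cD$, and so $v\in\cE$. Thus $\cT:=\cV\setminus\cE$ is stable under each $\sigma_{i*}$. Proposition~\ref{contraction}(a) bounds the cardinality of $\cE$ in terms of $F$ alone, so there are only finitely many components of this kind as well.
\end{proof}

\section{The formal case}
\label{formal section}

We can now pass from formal invariants to rational ones.

\begin{theorem}
\label{formal theorem}
Let $\cX$ be a family over $k[[t]]$, with closed fiber $X_0$ and generic fiber $X_t$. Suppose that $X_0$ has a nonzero regular pluricanonical form and that invariants lift. Then $\rho(X_t)\ge\rho(X_0)$.
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{auxiliary section}. There is nothing to prove if $\rho(X_0)=0$, so we assume $e\le d-1$. Choose a finite tuple $z$ in $R$ which generates the function field of $X_t$ over $k((t))$. We apply Lemma~\ref{rank lemma} in the field $\widehat R[1/t]$, and then Lemma~\ref{lifting lemma}(c). This gives
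\begin{equation}
\label{rank equals W}
\rank\bM_n(z)=\dim_{\Lambda[1/t]}V_n(z)=\dim_MW_n(z).
\end{equation}
By Corollary~\ref{growth}, the left-hand side of \eqref{rank equals W} grows like $n^{d-\rho(X_t)}$. So we must show that $\dim_MW_n(z)=O(n^e)$. If $e=0$, this holds because $[L:M]$ is finite. We assume from now on that $e\ge1$.

Let $\cT$ be the set of tame valuations. It is stable under each $\sigma_{i*}$ by Lemma~\ref{tame stable}. By Lemmas~\ref{regular is tame} and \ref{almost all regular}, it contains all but finitely many prime divisors of $F$; let $E$ be the sum of the remaining ones.

For each tame prime divisor $D$ of $F$, let $c_D$ be the least constant allowed in Definition~\ref{tame definition} for our tuple $z$. All but finitely many $D$ belong to $\cD$, are regular, and are such that $A_D$ contains the entries of $z$. For these, $c_D=0$ by Lemma~\ref{regular is tame}. Hence $H:=\sum_Dc_DD$ is a divisor on $F$, and
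$$W_n(z)\subseteq\bigcup_{j\ge0}H^0(F,nH+jE).$$
Proposition~\ref{contraction}(b) gives the required estimate.
\end{proof}

\begin{example}
\label{parabolic example}
Theorem~\ref{formal theorem} is false for uniruled fibers. Consider the automorphism $(u,y)\mapsto(u+1,(1+t)y)$ of $\bP^1\times\bP^1$ over $k[[t]]$. The field of invariants of the closed fiber is $k(y)$, and $y$ lifts to the formal invariant
$$y(1+t)^{-u}=y\sum_{n\ge0}\binom{-u}{n}t^n.$$
The generic fiber, on the other hand, has no non-constant invariant rational function. Here $F$ is a projective line, and the coefficients have poles of growing order at the fixed point $u=\infty$, which is an ample divisor on $F$.
\end{example}

\section{The general case}
\label{general section}

We return to the family $\cX\lra B$ constructed in Section~\ref{reductions}. The following specialization theorem holds whatever the dimension of $B$.

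\begin{theorem}
\label{specialization theorem}
There exists $b\in B$ such that $\rho(b)=\rho(\eta)$ and $\delta(b)\le d-\rho(\eta)$.
\end{theorem}

\begin{proof}
Consider the points $b\in B$ satisfying
\begin{equation}
\label{budget}
\delta(b)+\rho(b)\le d.
\end{equation}
Every closed point is one of them. We choose such a point $b$ with $\rho(b)$ as small as possible, and we will prove that $\rho(b)=\rho(\eta)$.

Let $k$ be an algebraic closure of $\kappa(b)$; it is countable. We view $b$ as a point of $B(k)$, and we let $a\in k^r$ be its image in $\bA^r$. Since $B\lra\bA^r$ is \'etale, each $\gamma\in(tk[[t]])^r$ determines a unique morphism $\Spec k[[t]]\lra B$ which extends $b$ and lies above $a+\gamma$. Let $b_\gamma\in B$ be the image of the generic point. Then $b$ lies in the closure of $b_\gamma$, and $\kappa(b_\gamma)$ is a finite extension of the subfield $\Qbar(a+\gamma)$ of $k((t))$.

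By pullback we obtain a family $\cX_\gamma$ over $k[[t]]$. We write $R_\gamma$ for its local ring at the generic point of the closed fiber, and $L$ for the residue field, which does not depend on $\gamma$. By Corollary~\ref{growth}, the values of $\rho$ for the closed and the generic fiber of $\cX_\gamma$ are $\rho(b)$ and $\rho(b_\gamma)$, respectively.

\begin{claim}
\label{all arcs}
Invariants lift for $\cX_\gamma$, for every $\gamma\in(tk[[t]])^r$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{all arcs}.]
Suppose first that the entries of $\gamma$ are polynomials. Then $\Qbar(a+\gamma)\subseteq k(t)$, and so $\delta(b_\gamma)\le\delta(b)+1$. Lemma~\ref{semicontinuity} gives $\rho(b_\gamma)\le\rho(b)$. If this inequality were strict, then $b_\gamma$ would satisfy \eqref{budget}, contrary to the choice of $b$. Hence $\rho(b_\gamma)=\rho(b)$.

Consequently, the fraction field of $R_\gamma$ has transcendence degree $d-\rho(b)$ over its field of invariants. In an extension of valued fields, the transcendence degree of the residue extension is at most that of the extension itself. So $L$ has transcendence degree at most $d-\rho(b)$ over the residue field of $R_\gamma^S$. This residue field is contained in $L^S$, over which $L$ has transcendence degree exactly $d-\rho(b)$. Therefore $L^S$ is algebraic over it, and invariants lift by Lemma~\ref{lifting lemma}(a).

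Now let $\gamma$ be arbitrary, and fix $n\ge1$. Choose a tuple of polynomials $\gamma'$ congruent to $\gamma$ modulo $t^{n+1}$. The two morphisms to $B$ agree modulo $t^{n+1}$, and so $R_\gamma/t^{n+1}$ and $R_{\gamma'}/t^{n+1}$ are isomorphic as $k[[t]]$-algebras with an action of $S$. By the polynomial case and Lemma~\ref{lifting lemma}(b), the map $(R_\gamma/t^{n+1})^S\lra(R_\gamma/t^n)^S$ is surjective. Since $n$ is arbitrary, the same lemma shows that invariants lift for $\cX_\gamma$.
\end{proof}

Since $k$ is countable, we can choose $\gamma$ with entries which are algebraically independent over $k$. Then $b_\gamma=\eta$. Claim~\ref{all arcs} and Theorem~\ref{formal theorem} give $\rho(\eta)\ge\rho(b)$, and Lemma~\ref{semicontinuity} gives the reverse inequality. The bound for $\delta(b)$ is \eqref{budget}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general theorem}.]
Theorem~\ref{specialization theorem} provides the point required by Lemma~\ref{a good fiber suffices}.
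\end{proof}

\begin{proof}[Proof of Theorem~\ref{cyclic theorem}.]
The implication from (2) to (1) is the case of Theorem~\ref{general theorem} in which $S$ is generated by $\varphi$. Conversely, an invariant rational function takes the same value at all points of a well-defined orbit at which it is regular. If the orbit is Zariski dense, then the function is constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite volume}.]
We pass to the usual cyclic cover on which $\omega$ has an $m$-th root. If $\omega$ is a proper power of another rational pluricanonical form, then that form satisfies the hypothesis too. So we may assume that $\omega$ is not a proper power. Write $\omega=h\theta^{m}$, where $\theta$ is a nonzero rational $d$-form and $h\in K(X)$. Then $y^m-h$ is irreducible over $K(X)$, and it defines the function field of a variety $X'$.

For each $i$ we have $\sigma_i\omega=c_i\omega$ and $\sigma_i\theta=J_i\theta$, with $c_i\in K^*$ and $J_i\in K(X)^*$. Hence $\sigma_i$ extends to $K(X')$ by $\sigma_i(y):=c_i^{1/m}y/J_i$. The minimal polynomial over $K(X)$ of an invariant element of $K(X')$ has invariant coefficients, and so $\rho(X')=\rho(X)$.

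Let $v'$ be a divisorial valuation of $K(X')$, lying above the valuation $v$ of $K(X)$ with ramification index $\ell$. The ramification formula gives
$$m\bigl(v'(y\theta)+1\bigr)=\ell\bigl(v(\omega)+m\bigr)>0.$$
Thus $y\theta$ is a regular $d$-form on any smooth projective model of $X'$, and $X'$ is non-uniruled.

Shrink $U$ so that each $\varphi_i$ is defined on it, and take $X'$ to be the normalization of $U$ in $K(X')$. Theorem~\ref{general theorem} gives a point of $X'(K)$ whose orbit stays in the common domain of the lifted generators and has a closure of dimension $d-\rho(X)$. Since $X'\lra U$ is finite and equivariant, the image of this point in $U$ has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABR}
E.~Amerik, F.~Bogomolov, and M.~Rovinsky, \emph{Remarks on endomorphisms and rational points}, Compos. Math. \textbf{147} (2011), 1819--1842.

\bibitem{AC}
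E.~Amerik and F.~Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. \textbf{4} (2008), 509--545.

\bibitem{Bakker}
B.~Bakker, K.~DeVleming, S.~Filipazzi, R.~Laza, J.~Li, R.~Svaldi, C.~Wang, and J.~Zhao, \emph{Deformations of fibered Calabi--Yau varieties}, arXiv:2604.14024.

\bibitem{BGR}
J.~P.~Bell, D.~Ghioca, and Z.~Reichstein, \emph{On a dynamical version of a theorem of Rosenlicht}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 187--204; arXiv:1408.4744.

\bibitem{Bost}
J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

\bibitem{BDPP}
S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

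\bibitem{Cantat}
S.~Cantat, \emph{Invariant hypersurfaces in holomorphic dynamics}, Math. Res. Lett. \textbf{17} (2010), 833--841.

\bibitem{GSat}
D.~Ghioca and M.~Satriano, \emph{Density of orbits of dominant regular self-maps of semiabelian varieties}, Trans. Amer. Math. Soc. \textbf{371} (2019), 6341--6358.

\bibitem{GS}
D.~Ghioca and T.~Scanlon, \emph{Density of orbits of endomorphisms of abelian varieties}, Trans. Amer. Math. Soc. \textbf{369} (2017), 447--466; arXiv:1412.2029.

\bibitem{JXZ}
J.~Jia, J.~Xie, and D.-Q.~Zhang, \emph{Surjective endomorphisms of projective surfaces: the existence of infinitely many dense orbits}, Math. Z. \textbf{303} (2023).

\bibitem{KMM}
S.~Keel, K.~Matsuki, and J.~McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. \textbf{75} (1994), 99--119.

\bibitem{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press, 1998.

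\bibitem{MX}
Y.~Matsuzawa and J.~Xie, \emph{Arithmetic degree and its application to Zariski dense orbit conjecture}, preprint, 2024.

\bibitem{MS}
A.~Medvedev and T.~Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. (2) \textbf{179} (2014), 81--177.

\bibitem{NZ}
N.~Nakayama and D.-Q.~Zhang, \emph{Building blocks of \'etale endomorphisms of complex projective manifolds}, Proc. Lond. Math. Soc. (3) \textbf{99} (2009), 725--756; arXiv:0903.3729.

\bibitem{OAI-abundance}
OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OAI-mmp}
OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Xie-surfaces}
J.~Xie, \emph{The existence of Zariski dense orbits for endomorphisms of projective surfaces} (with an appendix in collaboration with T.~Tucker), arXiv:1905.07021.

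\bibitem{Xie-remarks}
J.~Xie, \emph{Remarks on algebraic dynamics in positive characteristic}, arXiv:2107.03559.

\bibitem{Zhang}
S.-W.~Zhang, \emph{Distributions in algebraic dynamics}, Surveys in Differential Geometry, vol.~10, International Press, 2006, 381--430.

\end{thebibliography}

\end{document}
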